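\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools}
\usepackage{thm-restate}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\CR}{\mathsf{CR}}
\newcommand{\CRu}{\mathsf{CR}_{\mathrm u}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{Tight Information-Theoretic Bounds for Online Set Cover:\\
$\Theta(\log m\log n)$ and $\Theta(\sqrt m)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Online set cover with $m$ sets and $n$ elements has a deterministic $O(\log m\log n)$-competitive algorithm. The known unconditional lower bounds fall short of this by a factor of $\log\log m+\log\log n$. This is true of the deterministic bound of Alon et al.\ and of Levin's recent randomized bound.

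We prove that every randomized algorithm has competitive ratio $\Omega(\log m\log n)$ whenever $\log^{2+\eps}n\le m\le 2^{n^{1/2-\eps}}$, for any fixed $\eps>0$. The bound holds for unweighted instances and an oblivious adversary, even if the algorithm knows the set system and has unlimited computation. Neither exponent in the range can be improved. We also give an $O(\sqrt m)$-competitive algorithm, which matches the $\Omega(\sqrt m)$ lower bound of Doron-Arad and Naor. Altogether we determine the optimal ratio up to a constant factor for all $m$ and $n$ outside the window $\omega(\log^2n)\le m\le\log^{2+o(1)}n$.
\end{abstract}

\section{Introduction}

In online set cover, elements of an $n$-element universe are requested one at a time. An algorithm has to keep them covered by buying sets from a family of $m$ sets, and it can never return a set. Its cost is compared with $\OPT$, the size of a smallest cover of the requests. In the \emph{known-instance} model the algorithm sees the whole set system at the start. In the \emph{unknown-instance} model it learns which sets contain an element only when that element is requested, and $n$ counts the requests. Lower bounds are stronger in the first model and upper bounds in the second.

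Alon, Awerbuch, Azar, Buchbinder, and Naor~\cite{AAABN09} introduced the problem and gave a deterministic $O(\log m\log n)$-competitive algorithm for known instances. Randomized rounding achieves the same ratio for unknown instances~\cite{AAABN06,BN09}. For deterministic algorithms, \cite{AAABN09} also proved a lower bound of
\begin{equation}\label{eq:old}
\Omega\left(\frac{\log m\log n}{\log\log m+\log\log n}\right)
\end{equation}
over a wide range of parameters. Feige and Korman~\cite{Korman04} obtained $\Omega(\log m\log n)$ for polynomial-time randomized algorithms, assuming $\mathrm{NP}\not\subseteq\mathrm{BPP}$.

For randomized algorithms of unrestricted running time, nothing beyond $\Omega(\log m)$ was known until recently. Doron-Arad and Naor~\cite{DN26} proved a lower bound of $\Omega(\sqrt m)$ on known instances with $n=2^m-1$. This is within a logarithmic factor of an upper bound of Korman~\cite{Korman04}, and it excludes a general ratio of $O(\log m\log^{1/2-\eps}n)$. They asked whether $O(\log m\log n)$ can be beaten when $m$ and $n$ are polynomially related, and in particular whether $O(\log(mn))$ is possible. Levin~\cite{Levin26} answered the second question by proving~\eqref{eq:old} for randomized algorithms in the unknown-instance model, for $\log^2n\le m\le2^n$. (For $m\le2^{\sqrt n}$ his proof loses only the term $\log\log n$.) The first question remained open.

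\begin{question}\label{q:main}
\emph{Can a randomized algorithm with unlimited computation be $o(\log m\log n)$-competitive when $m$ and $n$ are polynomially related? More generally, for which $m$ and $n$ is this possible?}
\end{question}

\subsection{Our Results}

Let $\CR(m,n)$ be the best competitive ratio that randomized algorithms can guarantee, against an oblivious adversary, on known unweighted set systems with at most $m$ sets and at most $n$ elements. Throughout, $m,n\ge2$ and logarithms are to base $2$. Our main result says that the algorithm of~\cite{AAABN09} is optimal.

\begin{restatable}{theorem}{mainthm}\label{thm:main}
For every $\eps>0$ there is $c>0$ such that $\CR(m,n)\ge c\log m\log n$ whenever
$\log^{2+\eps}n\le m\le2^{n^{1/2-\eps}}$.
\end{restatable}

\paragraph{Implications.}
In this range the optimal ratio is $\Theta(\log m\log n)$ for randomized algorithms in both models, and also for deterministic algorithms in the known-instance model. Thus Theorem~\ref{thm:main} closes the gap in~\eqref{eq:old}, and it removes the complexity assumption and the restriction on running time from the bound of~\cite{Korman04}. It also applies to problems that contain online set cover as a special case, such as online non-metric facility location~\cite{AAABN06}.

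\paragraph{The ratio as a function of $m$.}
Our second result removes the logarithmic gap between the bounds of~\cite{DN26} and~\cite{Korman04}.

\begin{restatable}{theorem}{sqrtthm}\label{thm:sqrt}
Unweighted online set cover has a randomized $O(\sqrt m)$-competitive algorithm, even in the unknown-instance model.
\end{restatable}

\paragraph{All values of $m$ and $n$.}
Both theorems fit into the following description. Write $\CRu(m,n)$ for the optimal ratio in the unknown-instance model with $m$ sets and at most $n$ requests, where $m$ and $n$ are given to the algorithm.

\begin{theorem}\label{thm:all}
The following bounds hold with absolute constants.
\begin{enumerate}
\item If $m\le\log^2n$, then $\CR(m,n)=\Theta(\sqrt m)$.
\item If $\log^2n\le m\le n$ and $\Delta:=\log(2m/\log^2n)$, then
\[
\Omega\left(\Big(1+\frac{\Delta^2}{\log m}\Big)\log n\right)\le\CR(m,n)\le O(\Delta\log n).
\]
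\item If $\log^2m\le n\le m$, then $\CR(m,n)=\Theta\big(\log m\cdot\log(2n/\log^2m)\big)$.
\item If $n\le\log^2m$, then $\CR(m,n)=\Theta(\sqrt n)$.
\item Items 1 and 2 also hold for $\CRu$. If $n\le m$, then
\[
\CRu(m,n)=\Theta\big(\min\{n,\ \log m\cdot\log(2+n/\log m)\}\big).
\]
\end{enumerate}
\end{theorem}

The lower bound in item 1 and the term $\Omega(\log n)$ in item 2 come from Levin's construction~\cite{Levin26}. The ratio $\Theta(\sqrt n)$ was known when $m$ is unrestricted~\cite{AAABN09,GKL21}.

As $m,n\to\infty$, the upper bounds are $o(\log m\log n)$ if $m\le\log^{2+o(1)}n$ or $m\ge2^{n^{1/2-o(1)}}$. Hence the range in Theorem~\ref{thm:main} is sharp, which answers both parts of Question~\ref{q:main}. The two bounds in item 2 match when $m=O(\log^2n)$ and when $m\ge\log^{2+\eps}n$. Between these two regimes we do not determine the ratio, and a factor of $o(\log\log n)$ remains.

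\subsection{Our Techniques}

We start from Levin's inner instance~\cite{Levin26}. The sets are the nodes of a binary tree, and the optimum is a hidden path that is revealed node by node. The adversary requests the frontier of every small subtree hanging from the last revealed node. This forces the algorithm to own a subtree with about $\log n$ nodes, half of which becomes useless in each round. A random coloring, which plays the role of the union-expanding families of~\cite{DN26}, then identifies nodes so that few sets remain.

To gain a further factor $d\approx\log m$, one might use a $2^d$-ary tree and reveal each letter one bit at a time. But this tree has $2^{\Theta(\sigma d)}$ rooted subtrees of size $\sigma$, so the adversary can afford only $\sigma\approx(\log n)/d$, and the gain disappears. We need the algorithm to replace its subtree $d^2$ times while the hidden path reveals only $O(d)$ bits. We achieve this by using $2^{O(d)}$ trees and revealing \emph{relations} among their hidden paths. The trees are cut into layers, each of constant height in the range of Theorem~\ref{thm:main}, and we spend $d^2$ steps on each layer.

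\paragraph{Below the current layer.}
The segments of the hidden paths in the current layer are the values of a random bilinear map with $d^2$ coefficients. Each step reveals one coefficient. The trees then split into groups of four whose segments sum to that coefficient. With high probability, no four segments that the algorithm already owns have the right sum. The requests can then ignore everything that it has bought below those segments.

\paragraph{Inside the current layer.}
The algorithm could instead keep its whole subtree inside the current layer. To make this expensive, we replace each node by $2^{O(d)}$ \emph{tokens}. A node counts as owned only if the algorithm has two of its tokens that satisfy the current linear constraint. Each step adds one bit to the constraint, so keeping a node costs $\Omega(1)$ tokens per step. Unpaired tokens can be avoided by a request, at the price of one bit of $\log n$ each. The algorithm therefore needs about $\log n$ of them, and we invalidate half of them every $d$ steps. Either way it pays $\Omega((\log n)/d)$ per step.

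Several ingredients are standard. The relations are the local decoding equations of the Hadamard code and its tensor square (see~\cite{KT00} for locally decodable codes). Polynomial constraints that arrive in rounds also appear in the online label-covering lower bound of Hoppenworth, Long, Mahabadi, and Tarnawski~\cite{HLMT26}. Enforcing an equality with complementary sets goes back to Lund and Yannakakis~\cite{LY94}; see also~\cite{NSS95,Feige98}. Invalidating sets by random halving is the idea behind the $\Omega(\log m)$ bound~\cite{AAABN06,Korman04}.

\paragraph{Many sets.}
For $m\gg n$ we use Levin's product construction, which builds on~\cite{Korman04}. Its requests record an entire random string, which makes the universe too large for the known-instance model. Ours record only a sliding window of the string.

\paragraph{The algorithm.}
If $\OPT\le k$, sampling a surviving cover and resampling when it fails takes $O(k\log(m/k))$ samples. We first buy a random subfamily $R$ of about $k^2$ sets, and we keep a sample $W$ as long as $R\cup W$ is feasible. A relative entropy argument reduces the number of samples to $O(k\log(2+m/k^2))$. The idea of studying the law of $R\cup W$ comes from proofs of the spread lemma~\cite{ALWZ21,MNSZ22}.

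\paragraph*{Organization.}
Section~\ref{sec:prelim} fixes terminology. Section~\ref{sec:constructions} builds the set system and its forcing batches. The lower bounds are proved in Section~\ref{sec:hardness} and the upper bounds in Section~\ref{sec:algorithms}. Section~\ref{sec:discussion} describes what is left open.

\section{Preliminaries}\label{sec:prelim}

We index the sets by $[m]=\{1,\dots,m\}$ and regard a purchased family as a subset of $[m]$. After each request, the purchased family must cover all requests so far. The cost is its final size. A randomized algorithm is \emph{$\alpha$-competitive} if its expected cost is at most $\alpha\cdot\OPT$ on every fixed nonempty request sequence. Running time is unrestricted. Repeated requests can be ignored, so $1\le\CR(m,n)\le\CRu(m,n)$.

\begin{definition}
An \emph{$(m,n,\alpha)$-hard distribution} consists of a set system with at most $m$ sets and at most $n$ elements, an integer $k\ge1$, and a distribution over nonempty request sequences, such that $\OPT\le k$ always, and every deterministic algorithm that knows the set system has expected cost at least $\alpha k$.
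\end{definition}

Averaging over the coins of a randomized algorithm shows that such a distribution implies $\CR(m,n)\ge\alpha$.

\paragraph*{Guessing the optimum.}
Suppose that for every $k\ge1$ some algorithm $\mathcal A_k$ has expected cost at most $\alpha k$ on all sequences with $\OPT\le k$. Then there is a $4\alpha$-competitive algorithm. It passes each request to $\mathcal A_k$, where $k$ is the least power of two that is at least the optimum of the current prefix, and it starts $\mathcal A_k$ when first needed. The values of $k$ used sum to less than $4\,\OPT$.

\paragraph*{Relative entropy.}
For distributions on a finite set, let $D(\mu\|\pi):=\sum_x\mu(x)\log\frac{\mu(x)}{\pi(x)}$. Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\pi(\supp\mu)\ge2^{-D(\mu\|\pi)}.
\end{equation}
We use Csisz\'ar's Pythagorean inequality~\cite{Csiszar75}; see also~\cite[Theorem~11.6.1]{CT06}. If $\pi$ has full support and $\mu^*$ minimizes $D(\cdot\|\pi)$ over a closed convex set $\mathcal P$ of distributions, then
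\begin{equation}\label{eq:pyth}
D(\mu\|\mu^*)\le D(\mu\|\pi)-D(\mu^*\|\pi)\qquad\text{for all }\mu\in\mathcal P.
\end{equation}

\paragraph*{Notation.}
We write $x_{\le j}$ for the first $j$ bits of $x\in\mathbb F_2^d$, and $\mathbf e_j$ for the $j$-th unit vector.

\section{The Combinatorial Constructions}\label{sec:constructions}

We first give two tools, and then define the set system and the requests.

\paragraph{Tokens and colors.}
Consider a finite rooted forest in which each non-root node carries some \emph{tokens}. A set $Y$ of tokens \emph{occupies} a node if it contains a token at that node. It is \emph{rooted} if the parent of every occupied node is either a root or occupied. The forest has \emph{branching} at most $b$ if the nodes of depth one carry at most $b$ tokens in total, and the children of any one node carry at most $b$ tokens in total. The next lemma adapts Levin's coloring lemma~\cite{Levin26}.

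\begin{lemma}\label{lem:color}
Let $S\ge1$ be an integer. The tokens of a forest with branching at most $b$ can be colored with $144b^2S$ colors so that every rooted set of at least $S$ tokens receives more than $S/2$ colors.
\end{lemma}

\begin{proof}
Deleting a deepest token keeps a set rooted, so it suffices to consider sets of size exactly $S$. Such a set is determined by a breadth-first search that records one membership bit for each token at depth one and for each token at a child of an occupied node. After padding with zeros, the record has $2Sb$ bits, of which $S$ are ones. There are therefore at most $\binom{2Sb}{S}\le(2eb)^S$ such sets.

Color the tokens independently and uniformly with $M:=144b^2S$ colors. If a fixed list of $S$ tokens gets at most $S/2$ colors, then at least $S/2$ of them repeat an earlier color. This has probability at most $2^S(S/M)^{S/2}=(6b)^{-S}$. Since $2e<6$, a union bound completes the proof.
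\end{proof}

Given a coloring, we form a set system whose sets are the colors and whose elements are certain sets of tokens. A color covers an element $A$ if some token of $A$ has that color. For a family $X$ of colors, let $Y(X)$ be the union of all rooted sets of tokens that use only colors from $X$. Then $Y(X)$ is rooted and grows with $X$. Its maximality gives the following property.
\begin{equation}\label{eq:closure}
\parbox{0.85\textwidth}{If $X$ covers $A$, and every token of $A$ is at a node whose parent is a root or is occupied by $Y(X)$, then $A\cap Y(X)\ne\emptyset$.}
\end{equation}

\paragraph{Universal families.}
The second tool is classical~\cite{KS73,NSS95}.

\begin{lemma}\label{lem:universal}
For every finite set $K$ with $|K|\ge2$ and every integer $\ell\ge1$, there is a family of $O(2^\ell\ell\log|K|)$ functions $K\to\{0,1\}$ that contains an extension of every partial function defined on at most $\ell$ points.
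\end{lemma}

\begin{proof}
There are at most $(2|K|+1)^\ell$ such partial functions. The probability that none of $N$ independent uniform functions extends a given one is at most $\exp(-N2^{-\ell})$. Apply a union bound.
\end{proof}

\paragraph{The forest.}
Fix integers $d\ge3$ and $\sigma\ge1$. Let $V:=\mathbb F_2^d$ and
\begin{equation}\label{eq:params}
h:=22+\left\lceil\frac{9\log\sigma}{d}\right\rceil,\qquad
q:=\left\lceil\frac\sigma h\right\rceil,\qquad
T:=qd^2,\qquad
S:=\sigma T2^{3d-9}.
\end{equation}
There is one tree for each $(u,w)\in V\times V$. Its nodes are the strings of length at most $2qh$ over the alphabet $V$, and the parent of a string is obtained by deleting its last letter. Nodes of different trees are distinct. For $s\in[2q]$, \emph{layer} $s$ consists of the nodes at depths $(s-1)h+1,\dots,sh$. A node at depth $sh$ is a \emph{gate} of layer $s$. Its \emph{value} is the vector in $V^h$ formed by its last $h$ letters.

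A non-root node $\nu$ carries one token $(\nu,v,x,a)$ for each $v,x,a\in V$. We call $v$ the \emph{corner} of the token. The forest has branching at most $2^{6d}$. Fix a coloring from Lemma~\ref{lem:color} for the value of $S$ in~\eqref{eq:params}.

\paragraph{The hidden cover.}
For all $s\in[2q]$ and $j,i\in[d]$, choose
\[
x_s\in V,\qquad c_{s,j}\in V,\qquad z_{s,j,i}\in V^h
\]
independently and uniformly. The \emph{hidden path} of tree $(u,w)$ runs from the root to the leaf obtained by concatenating the segments
\[
g_s(u,w):=\sum_{j,i\in[d]}u_jw_i\,z_{s,j,i},\qquad s=1,\dots,2q.
\]
Let $W$ consist of the tokens
\[
\Big(\nu,\ v,\ x_s,\ \sum_{j\in[d]}v_jc_{s,j}\Big),
\]
where $s\in[2q]$, the node $\nu$ lies in layer $s$ on a hidden path, and $v\in V$. Thus $|W|=2qh\cdot2^{3d}$.

\paragraph{Steps and cells.}
A \emph{step} is a triple $t=(s,j,i)\in[q]\times[d]\times[d]$. We order the steps lexicographically and identify them with $1,\dots,T$. Step $t$ \emph{reveals} the vector $z_t=z_{s,j,i}$, the $i$-th bit of $c_{s,j}$, and, if $i=1$, the $j$-th bit of $x_s$. Let $\mathcal F_t$ denote everything revealed in steps $1,\dots,t$. The following notions refer to a fixed step $t=(s,j,i)$ and are determined by $\mathcal F_t$.
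\begin{itemize}
\item The \emph{anchor} of a tree is the node at depth $(s-1)h$ on its hidden path.
\item A token $(\nu,v,x,a)$ is \emph{live} if $\nu$ is in layer $s$ and $x_{\le j}=(x_s)_{\le j}$. The \emph{side} of a live token is the bit $v_j$, and its \emph{key} is the pair $\big(\nu,(a+v_jc_{s,j})_{\le i}\big)$.
\item A \emph{cell} consists of four trees $\{u,u+\mathbf e_j\}\times\{w,w+\mathbf e_i\}$ and two corners $\{v,v+\mathbf e_j\}$. Its tokens are those that lie in one of these trees and have one of these corners. The $2^{3d-3}$ cells partition the tokens.
\end{itemize}
In each cell the hidden cover satisfies two relations.
\begin{enumerate}
\item[(R1)] The values of the four layer-$s$ gates on the hidden paths sum to $z_t$. Indeed, by bilinearity their sum is $g_s(\mathbf e_j,\mathbf e_i)$.
\item[(R2)] At a layer-$s$ node on a hidden path, the two tokens of $W$ in the cell are live, lie on opposite sides, and have the same key. Indeed, for both of them $a+v_jc_{s,j}=\sum_{j'\ne j}v_{j'}c_{s,j'}$.
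\end{enumerate}

\paragraph{Forcing batches.}
Let $K$ be the set of all pairs consisting of a node and a binary string of length at most $d$, so that every key lies in $K$. Fix a family $\Phi$ from Lemma~\ref{lem:universal} with $\ell:=\sigma d$.

\begin{definition}\label{def:cut}
Fix a step $t=(s,j,i)$ and a cell. Choose
\begin{itemize}
\item a set $H$ of at most $\sigma$ nodes, each of which is a child of an anchor of the cell or of a node of $H$;
\item a set $Z\subseteq H$ of layer-$s$ gates, no four of which have values summing to $z_t$;
\item a function $\phi\in\Phi$.
\end{itemize}
The \emph{frontier} is the set of nodes outside $H$ whose parent is an anchor of the cell or lies in $H\setminus Z$. The \emph{cut} $A(H,Z,\phi)$ consists of the following tokens of the cell. At a frontier node deeper than layer $s$, it contains all of them. At a frontier node in layer $s$, it contains the live ones with $\phi(\text{key})=\text{side}$.
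\end{definition}

The \emph{forcing batch} of step $t$ consists of all cuts of all cells at that step, together with the singleton $\{\tau\}$ for each token $\tau\in W$ in layers $1,\dots,s-1$. The universe consists of all sets of tokens that occur in some batch for some outcome of the random choices. The set system is therefore fixed in advance. The adversary requests the batches of steps $1,\dots,T$, listing each according to a fixed order of the universe. The requests through step $t$ are determined by $\mathcal F_t$.

\begin{lemma}\label{lem:size}
The set system has at most $\sigma^22^{17d}$ sets and $2^{O(\sigma d)}$ elements. For every outcome, $\OPT\le2qh\cdot2^{3d}$.
\end{lemma}

\begin{proof}
Since $q\le\sigma$, the number of colors is $144\cdot2^{12d}S\le\sigma^2d^22^{15d}\le\sigma^22^{17d}$.

We have $qhd\le(\sigma+h)d\le\sigma d+23d+9\log\sigma=O(\sigma d)$. Hence the numbers of nodes, tokens, keys, and functions in $\Phi$ are all $2^{O(\sigma d)}$. A cut is determined by the step, the cell, its four anchors, the vectors $x_s$ and $c_{s,j}$, and the triple $(H,Z,\phi)$. Given the anchors, breadth-first search describes $H$ by a string of $(\sigma+4)2^d$ bits with at most $\sigma$ ones. So there are at most $(5e2^d)^\sigma$ choices of $H$, and then at most $2^\sigma$ choices of $Z$. Over all outcomes this gives $2^{O(\sigma d)}$ cuts and singletons.

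To bound $\OPT$, we show that $W$ meets every requested cut. By (R1), one of the four hidden paths of the cell has its layer-$s$ gate outside $Z$, and so it avoids $Z$. This path has at least $(q+1)h>\sigma$ nodes below its anchor. The first of them outside $H$ is a frontier node $\nu$. If $\nu$ is deeper than layer $s$, the cut contains both tokens of $W$ at $\nu$ in the cell. Otherwise it contains one of them, by (R2). Thus the colors of $W$ cover all requests.
\end{proof}

We now state what a batch forces. Let $\emptyset=Y_0\subseteq Y_1\subseteq\dots\subseteq Y_T$ be sets of tokens, and fix a step $t=(s,j,i)$ and a cell $G$. A node is \emph{matched} in $G$ if it carries two live tokens of $Y_t$ in $G$ with the same key and opposite sides. Define
\begin{align*}
\load_t(G):={}&\#\{\text{nodes matched in }G\}
+\frac1d\,\#\{\text{live tokens of }Y_t\text{ in }G\}\\
&+\#\{\text{tokens of }Y_t\setminus Y_{t-1}\text{ in }G\}.
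\end{align*}
A layer-$s$ gate is \emph{old} if $Y_{t-1}$ occupies it. Step $t$ is \emph{lucky} if some four old gates have values summing to $z_t$.

\begin{lemma}\label{lem:forcing}
Let $X_t$ be the colors that an algorithm has bought by the end of the batch of step $t$, and let $Y_t:=Y(X_t)$ for $t\ge1$. If step $t$ is not lucky, then $\load_t(G)\ge\sigma$ for every cell $G$.
\end{lemma}

\begin{proof}
Suppose that $\load_t(G)<\sigma$, where $t=(s,j,i)$. Call a node \emph{open} if it is matched in $G$, or if it is deeper than layer $s$ and carries a token of $Y_t$ in $G$. Build $H$ by a search. First examine all children of the four anchors. Whenever an examined node is open, add it to $H$, and examine its children unless it is an old gate. Let $Z$ be the set of old gates in $H$. The frontier is then exactly the set of examined nodes that are not open.

Every node of $H$ in layer $s$ is matched. A deeper node of $H$ descends from a layer-$s$ gate that is not old. Since $Y_{t-1}$ is rooted, it does not occupy this deeper node, which therefore carries a token of $Y_t\setminus Y_{t-1}$ in $G$. It follows that $|H|\le\load_t(G)<\sigma$. As the step is not lucky, $H$ and $Z$ satisfy Definition~\ref{def:cut}.

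Consider the live tokens of $Y_t$ in $G$ at frontier nodes. There are fewer than $\sigma d$ of them. Any two with the same key are on the same side, because no frontier node is matched. Hence some $\phi\in\Phi$ has $\phi(\text{key})\ne\text{side}$ for all of them. Frontier nodes deeper than layer $s$ carry no token of $Y_t$ in $G$. So the cut $A(H,Z,\phi)$ is disjoint from $Y_t$.

On the other hand, $X_t$ covers this cut, and $Y_t$ occupies every node of $H$. If $s=1$, the anchors are roots. If $s>1$, the singleton requests put the colors of all tokens of $W$ in layers $1,\dots,s-1$ into $X_t$. These tokens form a rooted set, so $Y_t$ occupies the anchors. By~\eqref{eq:closure} the cut meets $Y_t$, a contradiction.
\end{proof}

\section{The Hardness of Randomized Online Set Cover}\label{sec:hardness}

We first analyze the construction of Section~\ref{sec:constructions}. We then choose its parameters for $m\le n$ in Section~\ref{sec:few}, and extend it to $m\ge n$ in Section~\ref{sec:many}. The main point is that each token contributes only $O(1)$ to the total load in expectation.

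\begin{lemma}\label{lem:load}
Let $\emptyset=Y_0\subseteq Y_1\subseteq\dots\subseteq Y_T$ be random sets of tokens such that $Y_t$ is determined by $\mathcal F_t$, and $|Y_T|\le S$ always. Then
\[
\E\sum_{t}\sum_G\load_t(G)\le9S
\qquad\text{and}\qquad
\Pr[\text{some step is lucky}]\le\frac14.
\]
\end{lemma}

\begin{proof}
We bound the three terms of the load separately, using that the cells of a step partition the tokens.

\emph{New tokens.} These contribute $|Y_T|\le S$ in total.

\emph{Live tokens.} Call the steps $(s,j,1),\dots,(s,j,d)$ \emph{phase} $(s,j)$. Liveness does not change during a phase. Let $N_{s,j}$ be the number of tokens of $Y_{(s,j,d)}$ that are live in this phase, and let $N:=\sum_{s,j}N_{s,j}$. Because of the factor $1/d$, live tokens contribute at most $N$.

Fix a token in a layer $s\le q$, and condition on the event that $j$ is the least index for which it lies in $Y_{(s,j,d)}$. This event is determined by $\mathcal F_{(s,j,d)}$, so bits $j+1,\dots,d$ of $x_s$ are still uniform. The token is therefore live in phase $(s,j')$, for $j'\ge j$, with conditional probability at most $2^{-(j'-j)}$. Summing over $j'$ and then over $j$, its expected contribution to $N$ is at most twice the probability that it lies in $Y_T$. Hence $\E N\le2S$.

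\emph{Matched nodes.} Fix a phase $(s,j)$, a node $\nu$ in layer $s$, and two corners $\{v,v+\mathbf e_j\}$. At step $(s,j,i)$, consider the live tokens of $Y_{(s,j,i)}$ at $\nu$ with these corners. Let $\kappa_i$ be their number of distinct keys, and let $I_i$ indicate that two of them have the same key and opposite sides. From one step of the phase to the next, every key gains one bit and tokens are only added. Thus $\kappa_{i+1}\ge\kappa_i$.

Suppose that $i<d$ and $I_i=1$, and fix a witnessing pair using $\mathcal F_{(s,j,i)}$. The next bit of $c_{s,j}$ is uniform given $\mathcal F_{(s,j,i)}$, and it enters the key of exactly one of the two tokens. With probability $1/2$ the two keys become different, and then $\kappa_{i+1}\ge\kappa_i+1$. Therefore $\E I_i\le2\E[\kappa_{i+1}-\kappa_i]$ for $i<d$. Since also $I_d\le\kappa_d$,
\[
\E\sum_{i=1}^dI_i\le3\E\kappa_d.
\]
The sum of $\kappa_d$ over all phases, nodes, and pairs of corners is at most $N$. So matched nodes contribute at most $3\E N\le6S$ in expectation. The three bounds add up to $9S$.

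\emph{Lucky steps.} At step $t$ there are at most $S$ old gates. They are determined by $\mathcal F_{t-1}$, while $z_t$ is uniform in $V^h$ and independent of $\mathcal F_{t-1}$. By~\eqref{eq:params}, the probability that some step is lucky is at most
\[
TS^42^{-hd}\le\sigma^9d^{10}2^{12d-36}\cdot\sigma^{-9}2^{-22d}\le2^{-36}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:base}
There is an absolute constant $C\ge18$ such that for all integers $d\ge3$ and $\sigma\ge1$ there is a $\big(\sigma^22^{17d},\,2^{C\sigma d},\,\alpha\big)$-hard distribution with
\[
\alpha=\Omega\left(\frac{\sigma d^3}{d+\log\sigma}\right).
\]
\end{lemma}

\begin{proof}
Take the distribution of Section~\ref{sec:constructions}, fix a deterministic algorithm, and define $X_t$ and $Y_t$ as in Lemma~\ref{lem:forcing}. Let $\widehat Y_t:=Y_{t'}$, where $t'\le t$ is the last index with $|Y_{t'}|\le S$. The sequence $(\widehat Y_t)$ satisfies the hypotheses of Lemma~\ref{lem:load}.

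If $|Y_T|\le S$, the two sequences coincide. In that case Lemma~\ref{lem:forcing} shows that $(\widehat Y_t)$ has either a lucky step or total load at least $T\cdot2^{3d-3}\cdot\sigma=64S$. Lemma~\ref{lem:load} and Markov's inequality give
\[
\Pr[|Y_T|\le S]\le\frac14+\frac9{64}<\frac12.
\]
If $|Y_T|>S$, then $|X_T|>S/2$ by the choice of the coloring. Thus $\E|X_T|\ge S/4$. By Lemma~\ref{lem:size}, the distribution has the stated size and is hard with
\[
\alpha=\frac{S/4}{2qh\cdot2^{3d}}=\frac{\sigma d^2}{2^{12}h}.
\]
Finally, $h=O((d+\log\sigma)/d)$.
\end{proof}

\subsection{Few Sets}\label{sec:few}

When $m$ is close to $\log^2n$ or smaller, we use Levin's inner instance. We include its short analysis in order to check that it works in the known-instance model.

\begin{lemma}[Levin~\cite{Levin26}]\label{lem:levin}
For every integer $r\ge1$ there is an $(O(r^2),2^{O(r)},r/32)$-hard distribution.
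\end{lemma}

\begin{proof}
Take a complete binary tree of depth $2r$ with one token per non-root node, and identify tokens with nodes. Color it by Lemma~\ref{lem:color} with $b=2$ and $S=\lceil r^2/4\rceil$. Let $\nu_0,\nu_1,\dots,\nu_{2r}$ be a uniform root-to-leaf path. In round $t\in[r]$, request $\{\nu_t\}$. Also, for every connected set $H$ of fewer than $r$ nodes with top node $\nu_t$, request the set of nodes outside $H$ whose parent is in $H$. Over all paths there are $2^{O(r)}$ possible requests. The nodes $\nu_1,\dots,\nu_{2r}$ meet every request made, so $\OPT\le2r$.

Let $X_t$ be the colors bought by a deterministic algorithm through round $t$. Then $Y(X_t)$ contains $\nu_t$. It has at least $r$ nodes in the subtree of $\nu_t$, since otherwise taking these nodes as $H$ contradicts~\eqref{eq:closure}. Given the past, with probability at least $1/2$, at least $r/2$ of these nodes lie outside the subtree of $\nu_{t+1}$. Nodes lost in this way in different rounds are distinct. By comparison with a binomial variable, $|Y(X_r)|\ge r^2/4$ with probability at least $1/2$. Hence $\E|X_r|\ge r^2/16$.
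\end{proof}

\begin{proof}[Proof of the lower bounds in items 1 and 2 of Theorem~\ref{thm:all}]
Let $L:=\log n$. Lemma~\ref{lem:levin}, together with $\CR\ge1$ for small parameters, gives $\CR(m,n)=\Omega(\min\{\sqrt m,L\})$. This proves item 1 and the term $\Omega(L)$ of item 2.

For the other term, let $d:=\lfloor\log(m/L^2)/C\rfloor$. If $d<3$, then $\Delta=O(1)$ and we are done. Otherwise $d=\Theta(\Delta)$. Set $\sigma:=\lfloor L/(Cd)\rfloor$, which is positive because $Cd\le\log m\le L$. Then $\sigma^22^{17d}\le m$ and $2^{C\sigma d}\le n$. Since $d+\log\sigma=O(\log m)$, Lemma~\ref{lem:base} gives $\CR(m,n)=\Omega(L\Delta^2/\log m)$. The same bounds hold for $\CRu\ge\CR$.
\end{proof}

\subsection{Many Sets}\label{sec:many}

The next lemma is the sliding-window version of the product in~\cite{Levin26}.

\begin{lemma}\label{lem:product}
Given an $(m_0,n_0,\alpha)$-hard distribution and an integer $r\ge1$, there is a $\big((2m_0)^r,\,2r^2n_0,\,r\alpha/3\big)$-hard distribution in which every sequence has at most $rn_0$ distinct requests.
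\end{lemma}

\begin{proof}
Let $k$ be the bound on $\OPT$ in the given distribution, and let $\ell:=\lceil\log r\rceil$. For $y\in\{0,1\}^r$, let $\omega_i(y)$ be the last $\min\{i,\ell\}$ bits of $y_{\le i}$. The new sets are the tuples $(y,a_1,\dots,a_r)$, where $y\in\{0,1\}^r$ and each $a_i$ is an old set. The new elements are the triples $(i,w,e)$, where $i\in[r]$, $w\in\{0,1\}^{\min\{i,\ell\}}$, and $e$ is an old element. There are at most $r2^\ell n_0\le2r^2n_0$ of them. The tuple covers the triple if $\omega_i(y)=w$ and $a_i$ covers $e$.

Choose $y^*\in\{0,1\}^r$ uniformly. In round $i\in[r]$, draw an independent old sequence and request $(i,\omega_i(y^*),e)$ for each of its elements $e$ in order. Write a cover of each round as a list of $k$ old sets, allowing repetitions. Combining the lists entry by entry, with $y=y^*$, shows that $\OPT\le k$.

Fix a deterministic algorithm, and let $X$ be its final family. Let $N_i$ count the sets with $\omega_i(y)=\omega_i(y^*)$ that it owns at the end of round $i$. Conditioned on $y^*$ and the earlier rounds, the components $a_i$ of its sets with this window define a deterministic online algorithm for the old distribution. Hence $\E N_i\ge\alpha k$.

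The purchases in round $j$ are independent of the bits of $y^*$ after position $j$. So a set bought in round $j$ is counted in $N_i$, for $i\ge j$, with conditional probability at most $2^{-\min\{i-j,\ell\}}$. These probabilities sum to at most $2+r2^{-\ell}\le3$. Therefore $r\alpha k\le\sum_i\E N_i\le3\E|X|$.
\end{proof}

\begin{proof}[Proof of the remaining lower bounds in Theorem~\ref{thm:all}]
Let $L:=\log m$. For items 3 and 4, set $d:=\lfloor\log(n/(2L^2))/C\rfloor$.

If $d<3$, then $n=O(L^2)$ and the claimed bound is $\Omega(\sqrt n)$. A single set with a single element gives a $(1,1,1)$-hard distribution. Apply Lemma~\ref{lem:product} to it with $r:=\lfloor\min\{L,\sqrt{n/2}\}\rfloor$.

If $d\ge3$, we are in item 3, and $18d\le\log n\le L$. Lemma~\ref{lem:base} with $\sigma=1$ gives a $(2^{17d},2^{Cd},\Omega(d^2))$-hard distribution. Apply Lemma~\ref{lem:product} with $r:=\lfloor L/(18d)\rfloor\ge1$. The result has at most $2^{18dr}\le m$ sets and at most $2L^22^{Cd}\le n$ elements. It gives $\CR(m,n)=\Omega(rd^2)=\Omega(Ld)$, as claimed.

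For item 5 with $n\le m$, only requested elements count, so we set $d:=\lfloor\log(n/L)/C\rfloor$ instead. If $d<3$, then $n=O(L)$, and the first construction with $r:=\lfloor\min\{L,n\}\rfloor$ gives $\Omega(n)$. Otherwise the second construction makes at most $r2^{Cd}\le n$ distinct requests and gives $\Omega(Ld)$.
\end{proof}

The main theorem follows.

\mainthm*

\begin{proof}
If $m\le n$, item 2 of Theorem~\ref{thm:all} applies with $\Delta\ge\frac{\eps}{2+\eps}\log m$. If $m\ge n$, item 3 applies with $\log(2n/\log^2m)\ge2\eps\log n$.
\end{proof}

\section{The Matching Algorithms}\label{sec:algorithms}

By Section~\ref{sec:prelim}, we may assume that an integer $k\ge\OPT$ is given. Both lemmas in this section hold in the unknown-instance model.

\begin{lemma}\label{lem:planted}
There is a randomized algorithm with expected cost $O\big(k^2\log(2+m/k^2)\big)$ on every sequence with $\OPT\le k$.
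\end{lemma}

\begin{proof}
Fix the request sequence. We first describe a process with a parameter $p\in(0,1/2]$ that proposes covers. Let $R\subseteq[m]$ contain each index independently with probability $p$, and let $\pi$ be its law. For $W\subseteq[m]$, let $\pi_W$ be the law of $R\cup W$. This is $\pi$ conditioned on containing $W$, so $D(\pi_W\|\pi)=|W|\log(1/p)$.

Let $\mathcal C_t\ne\emptyset$ be the family of covers of size at most $k$ of the first $t$ requests. Let $\mathcal P_t$ be the convex hull of $\{\pi_W:W\in\mathcal C_t\}$, and let $\mu_t$ minimize $D(\cdot\|\pi)$ on $\mathcal P_t$. The sets $\mathcal P_t$ decrease with $t$. Hence $D(\mu_t\|\pi)$ is nondecreasing, and it lies in $[0,k\log(1/p)]$. An \emph{epoch} is a maximal interval of times on which $\lfloor D(\mu_t\|\pi)\rfloor$ is constant. The epochs depend only on the requests, and there are at most $1+k\log(1/p)$ of them.

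The process draws $R$ once. At the first time $\tau$ of each epoch, it writes $\mu_\tau$ as a convex combination of the laws $\pi_W$ with $W\in\mathcal C_\tau$. It draws $W$ according to the coefficients, independently of $R$, and proposes $R\cup W$ throughout the epoch. This proposal has law $\mu_\tau$. If $t$ is the last time of the epoch, then $\mu_t\in\mathcal P_\tau$, so~\eqref{eq:pyth} gives $D(\mu_t\|\mu_\tau)\le1$. By~\eqref{eq:jensen}, $\mu_\tau(\supp\mu_t)\ge1/2$. Every family in $\supp\mu_t$ covers the first $t$ requests. So with probability at least $1/2$ the proposal covers the entire epoch.

Now let $p:=k^2/(m+2k^2)$. The algorithm runs independent processes $\ell=0,1,2,\dots$ with parameters $2^{-\ell}p$. Write $R_\ell\cup W_\ell$ for the current proposal of process $\ell$. At the start it buys $\bigcup_\ell R_\ell$, at expected cost at most $2pm\le2k^2$. On each request it finds the least $\ell$ whose proposal covers the request, and buys $W_\ell$. Such an $\ell$ exists with probability one. If none exists, it buys any set that covers the request.

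Fix $\ell$ and consider the common refinement of the epochs of processes $0,\dots,\ell$. It has at most $(\ell+1)\big(1+k\ell+k\log(1/p)\big)$ intervals. On each interval $W_\ell$ is a single family of at most $k$ sets. It is bought there only if each of the processes $0,\dots,\ell-1$ fails to cover its own current epoch. By independence, this has probability at most $2^{-\ell}$. The total expected cost is thus at most
\[
2k^2+k\sum_{\ell\ge0}2^{-\ell}(\ell+1)\big(1+k\ell+k\log(1/p)\big)=O\big(k^2\log(1/p)\big),
\]
and $1/p=2+m/k^2$.
\end{proof}

We will use that for $1\le k\le L$,
\begin{equation}\label{eq:mono}
k\log\Big(2+\frac m{k^2}\Big)\le k\log\Big(2+\frac m{L^2}\Big)+2k\log\frac Lk\le3L\log\Big(2+\frac m{L^2}\Big).
\end{equation}

\sqrtthm*

\begin{proof}
If $k\le\sqrt m$, then Lemma~\ref{lem:planted} and~\eqref{eq:mono} with $L=\sqrt m$ give expected cost $O(k\sqrt m)$. If $k>\sqrt m$, buying all the sets costs $m\le k\sqrt m$.
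\end{proof}

For the other upper bounds we tune the usual multiplicative update with randomized rounding~\cite{AAABN06,AAABN09,BN09}.

\begin{lemma}\label{lem:round}
For every $\lambda\ge1$ there is a randomized algorithm with expected cost at most
\[
O\Big(k\lambda\log\Big(2+\frac m{k\lambda}\Big)\Big)+N2^{-\lambda}
\]
on every sequence with $\OPT\le k$ and at most $N$ distinct requests.
\end{lemma}

\begin{proof}
Give each set $i$ a weight $y_i:=k\lambda/m$ and an independent uniform threshold in $[0,1]$. Buy a set as soon as its weight reaches its threshold. When a request contained in the sets $A\subseteq[m]$ arrives, double all weights in $A$ for as long as $\sum_{i\in A}y_i<\lambda$ and $\max_{i\in A}y_i<1$. The request then remains uncovered with probability at most $e^{-\lambda}$, in which case we buy any set in $A$.

Each doubling adds less than $\lambda$ to the total weight. It also doubles a weight below $1$ that belongs to a fixed optimal cover. So there are $O(k\log(2+m/(k\lambda)))$ doublings. The expected number of threshold purchases is at most the final total weight, and the bound follows.
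\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:all}]
Item 1 follows from Theorem~\ref{thm:sqrt}. For item 2, let $L:=\log n$. If $k\le L$, use Lemma~\ref{lem:planted} and~\eqref{eq:mono}. If $k>L$, use Lemma~\ref{lem:round} with $\lambda=L$ and $N=n$. In both cases the expected cost is $O(kL\log(2+m/L^2))=O(kL\Delta)$. These algorithms work for unknown instances.

For items 3 and 4, let $L:=\min\{\log m,\sqrt n\}$. Before any request arrives, keep buying a set that covers more than $n/L$ uncovered elements of the universe, until there is none. This costs at most $L$. Since $\OPT\le k$, at most $kn/L$ distinct requests are left uncovered by these purchases. In item 4, buy one set for each of them, for a total of at most $2k\sqrt n$. In item 3, pass them to Lemma~\ref{lem:round} with $\lambda:=\log(2n/L^2)$. The expected cost is at most $L+O(k\lambda L)+kL=O(k\lambda L)$.

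For item 5, the bound $n$ is trivial, and the other bound is Lemma~\ref{lem:round} with $\lambda:=\log(2+n/\log m)$ and $N=n$.
\end{proof}

\section{Discussion and Open Questions}\label{sec:discussion}

In the range of Theorem~\ref{thm:main}, randomization and unlimited computation together improve on the algorithm of~\cite{AAABN09} by at most a constant factor. Our upper bounds for known instances can be written as one expression that is symmetric in $m$ and $n$:
\[
\CR(m,n)=O\left(\log(mn)\cdot\log\Big(1+\frac{\sqrt{\min\{m,n\}}}{\log(mn)}\Big)\right).
\]
We have proved it tight outside the window $\omega(\log^2n)\le m\le\log^{2+o(1)}n$.

\begin{question}
Is $\CR(m,n)=\Omega\big(\log n\cdot\log(2m/\log^2n)\big)$ for all $\log^2n\le m\le n$?
\end{question}

Our construction loses a factor of $h=\Theta(1+(\log\sigma)/d)$ here. A layer needs $\Omega(\log\sigma)$ bits to make lucky steps rare, but it yields only $d^2$ steps, however high it is.

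\paragraph{Efficiency.}
The algorithm of Theorem~\ref{thm:sqrt} keeps track of all small covers. By~\cite{DN26}, no algorithm with $\mathrm{poly}(m)$ memory can achieve its ratio. We do not know whether the ratio $O(\sqrt m)$ can be achieved in time polynomial in $m$ and $n$.

\end{document}
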